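\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}
\usepackage[divide={2.45cm,*,2.45cm}]{geometry}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\T}{\textnormal{T}}
\newcommand{\oT}{\overline{\textnormal{T}}}
\newcommand{\nH}{\textnormal{H}}
\newcommand{\GL}{\textnormal{GL}}
\newcommand{\cind}{\textnormal{c-ind}}
\newcommand{\res}{\textnormal{res}}
\newcommand{\cores}{\textnormal{cor}}
\newcommand{\ord}{\textnormal{ord}}
\newcommand{\hgt}{\textnormal{ht}}
\newcommand{\gr}{\textnormal{gr}}
\newcommand{\supp}{\textnormal{supp}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
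\newcommand{\cO}{\mathcal{O}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}

\begin{document}

\title{Supersingular cohomology classes and flatness of universal modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group with connected center over a $p$-adic field $F$, $K$ a hyperspecial subgroup, and $V$ a mod-$p$ highest weight representation of $K$. We determine the projective dimension of $\textnormal{c-ind}_K^G(V)$ over the spherical Hecke algebra in terms of the supersingular classes in the cohomology of unipotent subgroups of $K$. For the trivial weight of $\textnormal{GL}_n(\mathbb{Q}_p)$, the module is flat if and only if $n\leq p+1$. For $F$ unramified and $V$ a $p$-regular weight, it is flat if and only if $V$ lies in the lowest alcove. We also prove the Schneider--Teitelbaum conjecture on invariant norms, in any rank, for unramified $F$ and $p$-small weights.
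\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a split reductive group over a $p$-adic field $F$, and $K$ a hyperspecial subgroup. Every irreducible smooth mod-$p$ representation of $G$ is a quotient of a \emph{universal module} $M(V) := \cind_K^G(V)$, where $V$ is a weight, that is, an irreducible mod-$p$ representation of $K$. The endomorphism algebra $\cH$ of $M(V)$ is commutative \cite{herzig:satake}, and its eigenvalues organize the classification of irreducible representations \cite{BL, herzig:gln}. The structure of $M(V)$ as an $\cH$-module is poorly understood at the supersingular eigenvalues, which are those of most interest for the mod-$p$ Langlands program.

Kozio\l{} \cite{koziol} discovered that supersingular Hecke modules occur in the first pro-$p$-Iwahori cohomology of the trivial representation, unless $F=\qp$ and $G$ is of type $A_1$ (for irreducible root systems and $p\geq 5$). He observed that this runs parallel to the expected failure of Hecke modules to control representations. Our aim is to prove a precise relation of this kind for the spherical Hecke algebra: supersingular classes of low degree measure exactly how far the functor $\fm\longmapsto M(V)\otimes_{\cH}\fm$ is from being exact.

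The flatness of $M(V)$ has been studied by several authors. Barthel--Livn\'e \cite{BL} proved that $M(V)$ is free for $\GL_2(F)$. For the trivial weight of $\GL_n(F)$, the question goes back to Lazarus \cite{lazarus}, who worked in characteristic different from $p$; Bella\"iche--Otwinowska \cite{BO} proved flatness for $n=3$ over every coefficient ring. Grosse-Kl\"onne \cite{GK} gave a sufficient condition for general $G$, verified it for $F=\qp$ and $p$-small weights, and deduced cases of the conjectures of Schneider--Teitelbaum \cite{ST} and Breuil--Schneider \cite{BS} on invariant norms. We know of no earlier example of a weight for which flatness fails.

We now describe the results. Assume that the center of $G$ is connected; the prime $p$ is arbitrary. After fixing notation in Sections \ref{notation} and \ref{heckealg}, we study in Section \ref{calc} a Hecke action on the cohomology of the unipotent part of the pro-$p$-Iwahori subgroup. Sections \ref{upper} and \ref{lower} then give the following.

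\begin{thm*}[Theorem \ref{main}]
Let $V$ be a highest weight module. The projective dimension and the flat dimension of $M(V)$ over $\cH$ are both equal to
$$\max\big\{|J| - j ~:~ J\subset \Pi,~ \nH^j(U_J,V^J)~\textnormal{has a supersingular constituent}\big\}.$$
If this number is $0$, then $M(V)$ is free.
\end{thm*}

Here $\Pi$ is the set of simple roots, $U_J$ is the group of integral points of the maximal unipotent subgroup of the Levi subgroup attached to $J$, and $V^J$ is the corresponding top layer of $V$. Highest weight modules are defined in Subsection \ref{coeffs}; they include all weights when the derived group of $G$ is simply connected. The maximum can be read off from the dimensions of the spaces $\nH^j(U_J,V^J)$ (Corollary \ref{numerical}). We use this in Sections \ref{small} and \ref{trivial} to obtain the next result.

\begin{thm*}[Theorems \ref{alcove} and \ref{threshold}]\hfill
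\begin{enumerate}[(a)]
\item Suppose $F/\qp$ is unramified, and let $V=\bigotimes_\tau L(\lambda_\tau)$ with every $\lambda_\tau$ $p$-restricted and $p$-regular. Then $M(V)$ is flat over $\cH$ if and only if every $\lambda_\tau$ lies in the lowest alcove.
\item Let $G=\GL_n(\qp)$, and let $V$ be the trivial weight. Then $M(V)$ is flat over $\cH$ if and only if $n\leq p+1$. Its projective dimension is at least $\lfloor n/(p+2)\rfloor$.
\end{enumerate}
\end{thm*}

Thus the characteristic $p$ form of Lazarus's question has a negative answer for every $p$. On the other hand, freeness lifts to characteristic $0$.

\begin{thm*}[Corollary \ref{norms}]
Suppose $F/\qp$ is unramified, and let $\sigma$ be an irreducible $\qp$-algebraic representation of $G$ with $p$-small highest weights. Let $\chi$ be a character of the Banach--Hecke algebra of $\sigma$. Then the specialization of $\cind_K^G(\sigma)$ at $\chi$ is nonzero and has a $G$-invariant norm.
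\end{thm*}

For $F=\qp$ this is due to Grosse-Kl\"onne. For $\GL_n(F)$ and generic $\chi$, it is contained, under mild conditions on $p$, in the global results of \cite{CEGGPS}. We do not prove the conjecture for large weights, or for general ramified $F$.

The upper bound in Theorem \ref{main} passes to leading terms of Hecke operators on the building, an idea taken from \cite{BO} and \cite{GK}. The main new point is the lower bound, which shows that terms of lower order never reduce the projective dimension. It uses a derived Jacquet functor of the kind studied by Emerton \cite{emerton} and Heyer \cite{heyer}; for its values on universal modules of $p$-small weight, see \cite{KP}. Lemma \ref{ordinary} is modelled on calculations in \cite{emerton} and \cite{hauseux}. Finally, part (a) of the second theorem may be compared with \cite{FLLMR}, where supersingular loci of codimension one are found in certain components of the Emerton--Gee stack. We prove no relation between the two statements.

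\bigskip

\section{Notation and Preliminaries}\label{notation}

\subsection{Basic notation}
Let $F/\qp$ be an extension of degree $d$, with ring of integers $\fo$, maximal ideal $\fp=\varpi\fo$, and residue field $k_F$ of order $q$. Let $E/\qp$ be a finite extension admitting $d$ embeddings $\tau:F\to E$, with ring of integers $\cO$ and residue field $C$. Cohomology of profinite groups is continuous cohomology.

Let $\bG$ be a split connected reductive group over $\fo$ with connected center, and $\bB=\bT\bU$ a Borel subgroup. Italic letters denote groups of $F$-points. We set $K:=\bG(\fo)$ and $U_0:=\bU(\fo)$. We write $\Pi\subset\Phi^+\subset\Phi$ for the simple roots, positive roots and roots, $u_\beta$ for the root homomorphisms, and $\rho$ for half the sum of the positive roots. Put $r:=|\Pi|$.

Let $\Lambda:=X_*(\bT)$, with dominant monoid $\Lambda^+$ and central sublattice $\Lambda_Z$. We write $\varpi^\mu:=\mu(\varpi)$, and $\mu^+$ for the dominant conjugate of $\mu$. As the center is connected, we may choose $\omega_\alpha\in\Lambda$ with $\langle\beta,\omega_\alpha\rangle=\delta_{\alpha,\beta}$ for $\alpha,\beta\in\Pi$. Then $\Lambda^+=\Lambda_Z\oplus\bigoplus_\alpha\bbN\omega_\alpha$.

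\subsection{Weyl groups and cones}
Let $W_0$ be the Weyl group, with length function $\ell$. For $w\in W_0$ we fix a lift $\widehat{w}\in K$, and let $\supp(w)\subset\Pi$ be the set of simple roots occurring in a reduced expression. For $J\subset\Pi$, let $\bL_J$ be the standard Levi subgroup, $U_J:=(\bU\cap\bL_J)(\fo)$, $W_J$ the Weyl group of $\bL_J$, and $W^J$ the set of minimal representatives of $W_0/W_J$.

Let $\fc_J\subset\Lambda\otimes\bbR$ be the set of dominant vectors orthogonal to $J$. By a \emph{cone} we mean a set $\fc=w\fc_J$ with $w\in W^J$. The pair $(w,J)$ is determined by $\fc$, and $\fc$ has codimension $|J|$. We put
$$S(\fc):=\{\alpha\in\Pi:\omega_\alpha\notin\fc\}=J\cup\supp(w).$$

\subsection{Coefficients}\label{coeffs}
Fix a dominant weight $\lambda_\tau$ for each $\tau$. Let $H^0(\lambda_\tau)$ be the dual Weyl module and $L(\lambda_\tau)$ the socle of $H^0(\lambda_\tau)_C$, as in \cite{jantzen}. Set
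$$\sigma^\circ:=\bigotimes_\tau H^0(\lambda_\tau)_{\cO},\qquad \sigma:=\sigma^\circ\otimes_\cO E,$$
where $K$ (resp. $G$) acts on the factor indexed by $\tau$ through $\tau$.

A \emph{highest weight module} is a $K$-representation $V=\bigotimes_\tau V_\tau\subset\sigma^\circ\otimes C$, where each $V_\tau$ is a nonzero $\bG_C$-submodule of $H^0(\lambda_\tau)_C$. If the derived group of $\bG$ is simply connected, every weight has this form, by Steinberg's theorem. The module $V$ is graded by tuples of algebraic weights $\eta=(\eta_\tau)$. Let $V^J$ be the sum of the $V_\eta$ with $\lambda_\tau-\eta_\tau\in\bbZ J$ for all $\tau$. It is a highest weight module for $\bL_J$ (\cite[II.5.21]{jantzen}). The \emph{depth} of $V_\eta$ is $\sum_\tau\hgt(\lambda_\tau-\eta_\tau)$.

For $g\in K\varpi^\nu K$ with $\nu\in\Lambda^+$, define
$$f_g:=\prod_\tau\tau(\varpi)^{\langle\lambda_\tau,\nu\rangle}\cdot\sigma(g)^{-1}.$$
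If $g=\varpi^\mu$, then $f_g$ preserves $\sigma^\circ$, and its reduction is the projection $p_\mu$ onto the weight spaces with $\langle\eta_\tau,\mu\rangle=\langle\lambda_\tau,\mu^+\rangle$ for all $\tau$. It follows that every $f_g$ preserves $\sigma^\circ$ and induces an endomorphism of $V$.

\bigskip

\section{Hecke algebras}\label{heckealg}

\subsection{Definitions}
We write $[g,v]$ for the element $g\otimes v$ of $M(V)=C[G]\otimes_{C[K]}V$, and likewise for $M(\sigma^\circ)$ and $M(\sigma)$. For $\nu\in\Lambda^+$, the formula
$$\T_\nu[h,v]:=\sum_{g\in K\varpi^\nu K/K}[hg,f_gv]$$
defines a $G$-endomorphism of each of these modules. On $M(\sigma)\cong\cind_K^G(E)\otimes\sigma$ it is a multiple of the usual spherical Hecke operator, so the $\T_\nu$ commute. We put $\T_\alpha:=\T_{\omega_\alpha}$ and let the polynomial algebra
$$\cH_\cO:=\cO[\Lambda_Z][\T_\alpha:\alpha\in\Pi]$$
act through these operators. Set $\cH:=\cH_\cO\otimes C$. The algebra $\cH_\cO\otimes E$ is the full endomorphism algebra of $M(\sigma)$. If $V$ is a weight, then $\cH$ is the full endomorphism algebra of $M(V)$, by the unitriangularity of the Satake transform \cite{herzig:satake}.

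\subsection{Hecke action on cohomology}
Let $g=u\varpi^\mu$ with $u\in U$ and $\mu\in\Lambda$. We write $\mu(g):=\mu$ and $\Gamma_g:=U_0\cap gU_0g^{-1}$. For $\gamma\in\Gamma_g$ we have $f_g\gamma=(g^{-1}\gamma g)f_g$ on $V$. Following the description of Hecke operators in \cite[\S 3.3]{koziol}, we define $e_g$ as the composite
$$\nH^j(U_0,V)\xrightarrow{~\res~}\nH^j(\Gamma_g,V)\longrightarrow\nH^j(g^{-1}\Gamma_gg,V)\xrightarrow{~\cores~}\nH^j(U_0,V),$$
where the middle map is induced by conjugation and $f_g$. We abbreviate $e_{\varpi^\mu}$ to $e_\mu$.

\begin{defn}
A \emph{constituent} of the finite-dimensional space $\nH^j(U_0,V)$ is a composition factor for the algebra generated by all the $e_g$. It is \emph{supersingular} if it is killed by $e_\mu$ for every $\mu\notin\Lambda_Z$.
\end{defn}

This definition also applies to $\bL_J$ and $V^J$. Let $s_J(z)$ be the polynomial whose coefficient of $z^j$ is the number of supersingular constituents of $\nH^j(U_J,V^J)$, and put
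$$b_J(z):=\sum_j\dim\nH^j(U_J,V^J)\,z^j,\qquad \delta(V):=\max_{J\subset\Pi}\big(|J|-\ord(s_J)\big).$$
Here $\ord$ is the order of vanishing at $z=0$. Since $s_\emptyset=1$, we have $\delta(V)\geq0$.

\bigskip

\section{Calculations for Hecke action}\label{calc}

\begin{lemma}\label{cones}
Every constituent of $\nH^j(U_0,V)$ is one-dimensional. For each constituent there is a unique cone $\fc$ such that
\begin{enumerate}[(a)]
\item $e_\mu$ acts by a nonzero scalar if and only if $\mu\in\fc$;
\item $e_g$ acts by $0$ whenever $\mu(g)\notin\fc$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first filter $V$. Let $g=u\varpi^\mu\in K\varpi^\nu K$, so that $\mu^+\leq\nu$ (\cite[Proposition 4.4.4]{BT}). The map $f_g$ preserves the filtration by depth. On the graded piece $V_\eta$ it acts by the reduction of
$$\prod_\tau\tau(\varpi)^{\langle\lambda_\tau,\nu\rangle-\langle\eta_\tau,\mu\rangle}.$$
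All the exponents are nonnegative. This scalar therefore vanishes unless $\mu$ lies in the set
$$D_\eta:=\{\mu:\langle\eta_\tau,\mu\rangle=\langle\lambda_\tau,\mu^+\rangle~\textnormal{for all}~\tau\},$$
and it equals $1$ if $g=\varpi^\mu$ with $\mu\in D_\eta$. The group $U_0$ acts trivially on the graded pieces.

Next we filter $U$ by normal subgroups of $B$, with successive quotients the root groups in order of decreasing height. Each step is a central extension $1\to u_\beta(\fo)\to\overline{U}_0\to\overline{U}{}'_0\to1$ of quotients of $U_0$. Using the images of $\Gamma_g$, we obtain operators $e_g$ on $\nH^*(\overline{U}_0,C)$ and $\nH^*(\overline{U}{}'_0,C)$. Restriction, conjugation and corestriction all induce maps of Hochschild--Serre spectral sequences; for corestriction, this follows from its description by Shapiro's lemma and the trace. On the page $E_2=\nH^*(\overline{U}{}'_0,C)\otimes\nH^*(\fo,C)$, the operator $e_g$ thus acts as $e_g\otimes\theta$, where $\theta$ is the composite
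$$\nH^*(\fo,C)\xrightarrow{~\res~}\nH^*(L,C)\cong\nH^*(\varpi^{-a}L,C)\xrightarrow{~\cores~}\nH^*(\fo,C).$$
Here $a=\langle\beta,\mu\rangle$, and $u_\beta(L)$ is the intersection of $u_\beta(F)$ with the image of $\Gamma_g$. The lattice $L$ is contained in $\fo\cap\varpi^a\fo$, with equality if $g=\varpi^\mu$.

Write $\theta_a$ for the operator obtained when $L=\fo\cap\varpi^a\fo$. In general $\theta=[\fo\cap\varpi^a\fo:L]\,\theta_a$, which is either $\theta_a$ or $0$. We have $\theta_{\pm a}=\theta_{\pm1}^a$ for $a\geq0$, and $\theta_1\theta_{-1}=\theta_{-1}\theta_1=q=0$. On $\nH^b(\fo,C)=\bigwedge^b\textnormal{Hom}(\fo,C)$, the operator $\theta_1$ is the identity for $b=0$ and nilpotent for $b>0$. By Poincar\'e duality, $\theta_{-1}$ is invertible for $b=d$ and nilpotent for $b<d$. Hence the $\theta_a$ can be simultaneously triangularized. A diagonal entry of $\theta_{\langle\beta,\mu\rangle}$ is nonzero exactly when $\mu$ lies in the set $D_\beta$ given by
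$$\langle\beta,\mu\rangle\geq0~~(b=0),\qquad \langle\beta,\mu\rangle=0~~(0<b<d),\qquad \langle\beta,\mu\rangle\leq0~~(b=d).$$

It follows that each constituent of $\nH^j(U_0,V)$ is a composition factor of some $V_\eta\otimes\bigotimes_{\beta\in\Phi^+}\nH^{b_\beta}(\fo,C)$. It is one-dimensional, and satisfies (a) and (b) with $\fc=D_\eta\cap\bigcap_\beta D_\beta$. The set $\bigcap_\beta D_\beta$ is a cone, since it is defined by a weak sign condition on every root. On this cone the functions $\langle\lambda_\tau,\mu^+\rangle-\langle\eta_\tau,\mu\rangle$ are linear and nonnegative, so $\fc$ is one of its faces. Uniqueness follows from (a).
\end{proof}

For an endomorphism $e$ of a finite-dimensional space, the \emph{invertible part} of $e$ is the image of $e^n$ for large $n$. Its formation is exact.

\begin{lemma}\label{ordinary}
Let $w\in W^J$, and let $\mu\in\Lambda$ lie in the relative interior of $w\fc_J$. The invertible part of $e_\mu$ on $\nH^j(U_0,V)$ is isomorphic to $\nH^{j-d\ell(w)}(U_J,V^J)$.
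\end{lemma}

\begin{proof}
Put $t:=\varpi^\mu$. Let $U^+$, $U^0$ and $U^-$ be the products of the groups $u_\beta(\fo)$, $\beta\in\Phi^+$, for which $\langle\beta,\mu\rangle$ is positive, zero and negative, respectively. Then $U^0=\widehat{w}U_J\widehat{w}^{-1}$, and $U^-$ has dimension $D:=d\ell(w)$. Set $Y:=U^-\rtimes U^0$. The groups $\Gamma_n:=\Gamma_{t^n}=Y\cdot t^nU^+t^{-n}$ decrease, with intersection $Y$.

Conjugation by $t^{-1}$ together with $p_\mu$, followed by corestriction from $t^{-1}Yt$, defines an operator $e'$ on $\nH^*(Y,V)$. In the same way, conjugation by $t^{-n}$ defines a map $a_n:\nH^*(\Gamma_n,V)\to\nH^*(U_0,V)$. As $U_0=YU^+$, the double coset formula gives
$$e_\mu^n=a_n\circ\res_{\Gamma_n},\qquad \res_Y\circ a_n=e'^{\,n}\circ\res_Y.$$
Now $\nH^*(Y,V)=\varinjlim_n\nH^*(\Gamma_n,V)$. The first identity shows that $e_\mu$ is nilpotent on the kernel of $\res_Y:\nH^*(U_0,V)\to\nH^*(Y,V)$, and the second shows that $e'$ is nilpotent on its cokernel. So $\res_Y$ is an isomorphism on invertible parts.

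Since $t$ centralizes $U^0$, the operator $e'$ acts on the spectral sequence
$$\nH^a(U^0,\nH^b(U^-,V))\Longrightarrow\nH^{a+b}(Y,V)$$
through the analogous operator on $\nH^b(U^-,V)$. The group $U^-$ is a Poincar\'e group of dimension $D$ (\cite[I.4.5]{serre}). The transpose of the $n$-th power of this operator therefore factors through the restriction
$$\nH^{D-b}(U^-,V^*)\longrightarrow\nH^{D-b}(t^{-n}U^-t^n,V^*),$$
which vanishes for $b<D$ and $n$ large. On $\nH^D(U^-,V)\cong V_{U^-}$, the operator is a nonzero multiple of $p_\mu$, so its invertible part is $p_\mu V=\widehat{w}V^J$. This identification respects $U^0$, because a pro-$p$ group has no nontrivial characters over $C$. The invertible part of $\nH^j(Y,V)$ is thus $\nH^{j-D}(U^0,\widehat{w}V^J)$.
\end{proof}

For a cone $\fc$, let $P(\fc)$ be the polynomial whose coefficient of $z^j$ is the number of constituents of $\nH^j(U_0,V)$ with cone $\fc$. For $S\subset\Pi$, put
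$$a_S(z):=\sum_{J\subset S}(-1)^{|S\smallsetminus J|}b_J(z).$$

\begin{cor}\label{numerical}\hfill
\begin{enumerate}[(a)]
\item For $w\in W^J$, we have $P(w\fc_J)=z^{d\ell(w)}s_J$.
\item We have $a_S=\sum_{S(\fc)=S}P(\fc)$.
\item We have $\delta(V)=\max_{S\subset\Pi}\big(|S|-\ord(a_S)\big)$.
\end{enumerate}
\end{cor}

\begin{proof}
\begin{enumerate}[(a)]
\item The cones containing $w\fc_J$ are the $ww'\fc_{J'}$ with $J'\subset J$ and $w'\in W_J\cap W^{J'}$. For these, $ww'\in W^{J'}$ and $\ell(ww')=\ell(w)+\ell(w')$. Lemmas \ref{cones} and \ref{ordinary} give
\begin{equation}\label{recursion}
\sum_{J',w'}P(ww'\fc_{J'})=z^{d\ell(w)}b_J.
\end{equation}
Comparing with the case $w=1$, we obtain $P(w\fc_J)=z^{d\ell(w)}P(\fc_J)$ by induction on $|J|$. Equation \eqref{recursion} then expresses $P(\fc_J)$ recursively in terms of the $b_{J'}$ with $J'\subset J$. The same recursion for the group $\bL_J$ computes $s_J$.

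\item We have $S(\fc)\subset J$ if and only if $\fc\supset\fc_J$. So the claim is the M\"obius inversion of \eqref{recursion} for $w=1$.

\item For $\fc=w\fc_J$ we have $|S(\fc)|\leq|J|+\ell(w)$. By (a), $|S(\fc)|-\ord(P(\fc))\leq|J|-\ord(s_J)$, with equality for $w=1$. Now apply (b), noting that the $P(\fc)$ have nonnegative coefficients.\qedhere
\end{enumerate}
\end{proof}

\bigskip

\section{The upper bound}\label{upper}

For $\mu\in\Lambda^+$, let $N_\mu\subset M(V)$ be the span of the elements $[b,v]$ with $b\in U_0\varpi^\mu$, and set $N:=\bigoplus_{\mu\in\Lambda^+}N_\mu$. We define $U_0$-equivariant maps $\oT_\alpha:N_\mu\to N_{\mu+\omega_\alpha}$ by
$$\oT_\alpha[b,v]:=\sum_{g\in U_0\varpi^{\omega_\alpha}K/K}[bg,f_gv].$$
Let $I\subset K$ be the preimage of $\bB(k_F)$, and define $n(g)\in\bbN$ by $|IgK/K|=q^{n(g)}$. We filter $M(V)$ by giving $[g,v]$ degree $n(g)$. We grade $\cH$ by giving $\T_\alpha$ degree $\langle2\rho,\omega_\alpha\rangle$ and $\Lambda_Z$ degree $0$.

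\begin{lemma}\label{leading}
The $\cH$-module $M(V)$ is filtered, and $\gr\,M(V)$ is a direct sum of shifted copies of $N$, with $\T_\alpha$ acting by $\oT_\alpha$. The same holds for $M(\sigma^\circ)$ over $\cH_\cO$.
\end{lemma}

\begin{proof}
Put $\varepsilon_\beta:=0$ for $\beta\in\Phi^+$ and $\varepsilon_\beta:=1$ otherwise, so that $I\cap u_\beta(F)=u_\beta(\fp^{\varepsilon_\beta})$. For $x\in\Lambda$, the roots with $\langle\beta,x\rangle\geq\varepsilon_\beta$ are those which are positive on the sum of $x$ and a small regular dominant vector. They form a positive system $w\Phi^+$. The elements $x$ with a given $w$ make up the set $x_w+w\Lambda^+$, where $x_w:=\sum_{\alpha\in\Pi}\varepsilon_{w\alpha}w\omega_\alpha$.

Set $I^w:=I\cap\widehat{w}U\widehat{w}^{-1}$ and $g_w:=\varpi^{x_w}\widehat{w}$, and let $x=x_w+w\mu$ with $\mu\in\Lambda^+$. By the Iwahori factorization, $I\varpi^xK=I^w\varpi^xK$, and the stabilizer of $\varpi^xK$ in $I^w$ is $g_w\varpi^\mu U_0\varpi^{-\mu}g_w^{-1}$. Since $G=\bigsqcup_xI\varpi^xK$, we obtain
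$$M(V)=\bigoplus_{w\in W_0}~\bigoplus_{u\in I^w/g_wU_0g_w^{-1}}ug_wN,$$
and $ug_wN_\mu$ lies in degree $n(g_w)+\langle2\rho,\mu\rangle$.

Now let $h\in ug_wU_0\varpi^\mu$, so that $h\in I\varpi^x\widehat{w}$. For $\beta\in w\Phi^+$ we have $\varepsilon_{-\beta}+\langle\beta,x\rangle\geq1$. Hence the group $I':=K\cap h^{-1}Ih$ is contained in $I$. The element $\T_\alpha[h,v]$ is a sum over cosets $hgK$ with $g\in K\varpi^{\omega_\alpha}K$, and
$$q^{n(hg)}\leq q^{n(h)}\,|I'gK/K|\leq q^{n(h)+n(g)}.$$
For $y\in W_0\omega_\alpha$ we have $n(\varpi^y)=\langle2\rho,\omega_\alpha\rangle-|\{\beta\in\Phi^+:\langle\beta,y\rangle<0\}|$. So every term has degree less than $n(h)+\langle2\rho,\omega_\alpha\rangle$, apart from those with $g\in I\varpi^{\omega_\alpha}K=U_0\varpi^{\omega_\alpha}K$. These are the terms defining $\oT_\alpha$.
\end{proof}

\begin{lemma}\label{upperbound}
The projective dimension of $M(V)$ over $\cH$ is at most $\delta(V)$. If $\delta(V)=0$, then $M(V)$ is free. If $\delta(\sigma^\circ\otimes C)=0$, then $M(\sigma^\circ)$ is free over $\cH_\cO$.
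\end{lemma}

\begin{proof}
Write $\delta:=\delta(V)$. We have $N=C[\Lambda_Z]\otimes N'$, where $N'$ is the sum of the $N_\mu$ with $\mu\in\bigoplus_\alpha\bbN\omega_\alpha$. The representation $N_\mu$ is induced from the representation $[\varpi^\mu,V]$ of $\varpi^\mu U_0\varpi^{-\mu}$. Restricting to this subgroup, projecting onto $[\varpi^\mu,V]$ and conjugating, we obtain from Shapiro's lemma an isomorphism
$$\nH^j(U_0,N')\cong\nH^j(U_0,V)\otimes C[X_\alpha:\alpha\in\Pi].$$
For $y\in N_\mu$, the component of $\oT_\alpha y$ at $\varpi^{\mu+\omega_\alpha}K$ is obtained by applying $p_{\omega_\alpha}$ to the component of $y$ at $\varpi^\mu K$. Therefore $\oT_\alpha$ acts on the right-hand side as $e_{\omega_\alpha}\otimes X_\alpha$.

A constituent of $\nH^j(U_0,V)$ with cone $\fc$ contributes a subquotient $C[X_\alpha:\alpha\in\Pi]$. On it, $\oT_\alpha$ acts by $0$ for $\alpha\in S(\fc)$, and by a nonzero multiple of $X_\alpha$ otherwise. Its Koszul cohomology vanishes in degrees less than $r-|S(\fc)|$. By Corollary \ref{numerical} we have $|S(\fc)|\leq j+\delta$. Hence the Koszul cohomology of $\nH^j(U_0,N')$ vanishes in degrees less than $r-j-\delta$.

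Let $\cK$ be the Koszul complex of the $\oT_\alpha$ on $N'$, placed in degrees $0,\ldots,r$. The hypercohomology spectral sequence now gives $\nH^i(U_0,\cK)=0$ for $i<r-\delta$. If $i$ is minimal with $\nH^i(\cK)\neq0$, then $\nH^i(U_0,\cK)=\nH^i(\cK)^{U_0}$, which is nonzero because $U_0$ is pro-$p$. So $\cK$ is exact in degrees less than $r-\delta$. Equivalently, the minimal graded free resolution of $N'$ over $C[\T_\alpha:\alpha\in\Pi]$ has length at most $\delta$.

By Lemma \ref{leading}, $\gr\,M(V)$ has a graded free resolution of length at most $\delta$. The filtration is exhaustive and bounded below, so this lifts to a free resolution of $M(V)$ of the same length.

For the last assertion, lift a homogeneous basis of $N'$ to the corresponding module for $\sigma^\circ$. The graded pieces of that module are finite and free over $\cO$, so the lift is again a basis by Nakayama's lemma. We conclude by Lemma \ref{leading} as before.
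\end{proof}

\bigskip

\section{The lower bound}\label{lower}

Let $\pi$ be a bounded complex of smooth $B$-representations over $C$. The compact open subgroups $U'\subset U$ are directed by inclusion, and we may form $\varinjlim_{U'}\nH^j(U',\pi)$ along the corestriction maps. The group $B$ acts on this space by conjugation, and $U$ acts trivially. Let $Q$ be the fraction field of $C[\Lambda]$, and write $t^\mu\in C[\Lambda]$ for the element acting as $\varpi^\mu$. We define
$$\cJ^j(\pi):=Q\otimes_{C[\Lambda]}\varinjlim_{U'}\nH^j(U',\pi).$$
If $\pi$ is exact in degrees less than $m$, then $\cJ^j(\pi)=0$ for $j<m$.

\begin{lemma}\label{jacquet}
We have $\cJ^j(M(V))\cong Q\otimes_C\nH^j(U_0,V)$. The operator $\T_\nu$ acts by
$$\sum_gt^{\mu(g)}\otimes e_g,$$
where $g$ runs through representatives of $U_0\backslash K\varpi^\nu K/K$ of the form $u\varpi^\mu$.
\end{lemma}

\begin{proof}
By the Iwasawa decomposition, $M(V)$ is the direct sum of the translates of $\cind_{U_0}^U(V)$ by the elements $\varpi^\mu$, $\mu\in\Lambda$. This representation is the union of the $\cind_{U_0}^{U'}(V)$ for $U'\supset U_0$. By Shapiro's lemma, the inclusion of $V$ followed by corestriction is an isomorphism $\nH^j(U_0,V)\cong\nH^j(U',\cind_{U_0}^{U'}(V))$. This proves the first assertion.

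The map $v\longmapsto\T_\nu[1,v]$ is the sum over $g$ of the traces, from $\Gamma_g$ to $U_0$, of the maps $v\longmapsto[g,f_gv]$. It therefore sends a class $c$ to the sum of the corestrictions to $U_0$ of the classes $[g,f_g\,\res_{\Gamma_g}c]$. In the direct limit we may corestrict to $gU_0g^{-1}$ instead. The result is the translate of $[1,e_gc]$ by $g$, which is $t^{\mu(g)}\otimes e_gc$.
\end{proof}

\begin{thm}\label{main}
Let $V$ be a highest weight module. The projective dimension and the flat dimension of $M(V)$ over $\cH$ are both equal to $\delta(V)$. In particular, the following are equivalent:
\begin{enumerate}[(a)]
\item $M(V)$ is flat over $\cH$;
\item $M(V)$ is free over $\cH$;
\item $\nH^j(U_J,V^J)$ has no supersingular constituent whenever $J\subset\Pi$ and $j<|J|$;
\item $z^{|S|}$ divides $a_S(z)$ for every $S\subset\Pi$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\delta'$ be the flat dimension. By Lemma \ref{upperbound} and Corollary \ref{numerical}, it suffices to prove the following: if $\nH^j(U_0,V)$ has a constituent whose cone $\fc$ has codimension $m$, then $\delta'\geq m-j$.

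Let $\Lambda_\fc$ be the intersection of $\Lambda$ with the span of $\fc$. By Lemmas \ref{jacquet} and \ref{cones}(b), the constituent gives a one-dimensional subquotient of $\cJ^j(M(V))$ on which $\cH$ acts through a homomorphism $\chi:\cH\to C[\Lambda_\fc]\subset Q$. The Krull dimension of $\cH$ is the rank of $\Lambda$, so the prime ideal $\ker(\chi)$ has height at least $m$. As $\cH$ is regular, $\ker(\chi)$ contains a regular sequence $h=(h_1,\ldots,h_m)$.

Let $\cK$ be the Koszul complex of $h$ on $M(V)$, placed in degrees $0,\ldots,m$. Its cohomology in degree $i$ is $\textnormal{Tor}^{\cH}_{m-i}(\cH/(h),M(V))$, which vanishes for $i<m-\delta'$. Hence
\begin{equation}\label{vanishing}
\cJ^i(\cK)=0\quad\textnormal{for}~i<m-\delta'.
\end{equation}

On the other hand, Koszul cohomology gives a spectral sequence
$$E_2^{a,b}=\nH^a\big(h;\cJ^b(M(V))\big)\Longrightarrow\cJ^{a+b}(\cK).$$
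The spaces $\cJ^b(M(V))$ are finite-dimensional over $Q$. So the row $b$ vanishes if the common generalized kernel of the $h_i$ is zero, and otherwise $E_2^{0,b}\neq0$. The second case occurs for $b=j$. Let $b\leq j$ be the lowest nonzero row. No nonzero differential enters or leaves $E^{0,b}$, and thus $\cJ^b(\cK)\neq0$. By \eqref{vanishing}, we get $j\geq b\geq m-\delta'$.
\end{proof}

\begin{rmk}
If $V$ is a weight, then $V^{U_0}$ is a line, and only degrees $j\geq1$ matter. So $M(V)$ is free in semisimple rank one. For the trivial weight of $\GL_3(F)$, the space $\nH^1(U_0,C)$ is the sum of the contributions of the two simple roots, so condition (d) holds. This recovers the mod-$p$ flatness results of \cite{BL} and \cite{BO}.
\end{rmk}

\bigskip

\section{Alcoves and invariant norms}\label{small}

A dominant weight $\lambda$ is \emph{$p$-small} if $\langle\lambda+\rho,\beta^\vee\rangle\leq p$ for all $\beta\in\Phi^+$, and \emph{$p$-regular} if none of these numbers is divisible by $p$. It lies in the \emph{lowest alcove} if it has both properties. It is \emph{$p$-restricted} if $\langle\lambda,\alpha^\vee\rangle<p$ for all $\alpha\in\Pi$.

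We use the following form of Kostant's theorem \cite{kostant}. The cohomology in degree $j$ of $\textnormal{Lie}(\bU)$ with coefficients in $H^0(\lambda)$ has dimension $|\{w\in W_0:\ell(w)=j\}|$ in characteristic $0$. The same holds in characteristic $p$ if $\lambda$ is $p$-small (\cite{PT}; see also \cite{UGA}). In the latter case $H^0(\lambda)_C=L(\lambda)$.

Let $\fu$ denote $\textnormal{Lie}(\bU)(\fo)$, regarded as a Lie algebra over $\bbZ_p$.

\begin{lemma}\label{liealg}
For $V=\sigma^\circ\otimes C$, we have
$$\dim_E\nH^j(\fu\otimes_{\bbZ_p}E,\sigma)\leq\dim_C\nH^j(U_0,V)\leq\dim_C\nH^j(\fu\otimes_{\bbZ_p}C,V).$$
\end{lemma}

\begin{proof}
Choose a $\bbZ_p$-basis $(x_i)$ of $\fo$. Write the elements of $U_0$ as ordered products of the $u_\beta(y_{\beta,i}x_i)$, with $y_{\beta,i}\in\bbZ_p$, and give $y_{\beta,i}$ degree $\hgt(\beta)$. The group law is then given by homogeneous polynomials.

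Let $\mathcal{P}$ be the ring of $\qp$-polynomials on $U_0$ with values in $\bbZ_p$, filtered by degree. The products of binomial coefficients $\binom{y}{n}$ form a basis adapted to the filtration. By Mahler's theorem, $\mathcal{P}\otimes C$ is the ring of locally constant functions on $U_0$. The coalgebra $\gr\,\mathcal{P}$ has as basis the products of the $y^n/n!$. This is the dual of the Poincar\'e--Birkhoff--Witt basis, so $\gr\,\mathcal{P}$ is the graded dual of the enveloping algebra of $\fu$.

Consider the complex of inhomogeneous cochains $\mathcal{P}^{\otimes\bullet}\otimes\sigma^\circ$. Let $\mathcal{F}_m$ be the subcomplex on which degree plus depth is at most $m$. Its terms are finite and free over $\cO$. For $k=C$ or $E$, the complex $\gr\,\mathcal{F}\otimes k$ is the graded bar complex computing $\nH^*(\fu\otimes k,\sigma^\circ\otimes k)$. This cohomology is finite-dimensional, so $\gr_m\mathcal{F}\otimes k$ is acyclic for large $m$. For such $m$, the complex $\mathcal{F}_m\otimes C$ computes $\nH^*(U_0,V)$, and the second inequality follows.

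Over $E$ the filtration is split by homogeneous polynomials, so $\mathcal{F}_m\otimes E$ computes $\nH^*(\fu\otimes E,\sigma)$. The first inequality follows from the universal coefficient theorem.
\end{proof}

\begin{thm}\label{free}
Suppose $F/\qp$ is unramified and every $\lambda_\tau$ is $p$-small. Then $M(\sigma^\circ)$ is free over $\cH_\cO$.
\end{thm}

\begin{proof}
Let $V=\sigma^\circ\otimes C$. Since $F$ is unramified, $\fu\otimes_{\bbZ_p}\cO$ is a product of $d$ copies of $\textnormal{Lie}(\bU)_\cO$, one acting on each factor of $\sigma^\circ$. By Kostant's theorem and the K\"unneth formula, the two bounds of Lemma \ref{liealg} agree. The same applies to each $\bL_J$, and we obtain
\begin{equation}\label{kostantcount}
b_J(z)=\Big(\sum_{w\in W_J}z^{\ell(w)}\Big)^d.
\end{equation}
Therefore $a_S$ is the sum of the monomials $z^{\sum_\tau\ell(w_\tau)}$ over the tuples $(w_\tau)\in W_0^d$ with $\bigcup_\tau\supp(w_\tau)=S$. Each exponent is at least $|S|$. So $\delta(V)=0$ by Corollary \ref{numerical}, and Lemma \ref{upperbound} applies.
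\end{proof}

The operators $\T_\nu$ form an orthonormal basis of the Banach--Hecke algebra of $\sigma$ (\cite{ST}, \cite[\S2]{BS}). Its continuous $E$-valued characters therefore map $\cH_\cO$ into $\cO$. The conjecture of Schneider--Teitelbaum predicts that the corresponding specializations of $M(\sigma)$ have nonzero unitary completions.

\begin{cor}\label{norms}
Suppose $F/\qp$ is unramified and every $\lambda_\tau$ is $p$-small. For every $\cO$-algebra homomorphism $\chi:\cH_\cO\to\cO$, the representation $M(\sigma)\otimes_{\cH_\cO,\chi}\cO$ is nonzero and has a $G$-invariant norm.
\end{cor}

\begin{proof}
By Theorem \ref{free}, $M(\sigma^\circ)\otimes_{\cH_\cO,\chi}\cO$ is a nonzero free $\cO$-module. It is a $G$-stable lattice containing no $E$-line, so its gauge is an invariant norm.
\end{proof}

We now turn to larger weights. In the next lemma $F$ is arbitrary.

\begin{lemma}\label{weyl}
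Let $V=\bigotimes_\tau L(\lambda_\tau)$. Suppose that the $\lambda_\tau$ are $p$-restricted, and that the $\tau$ with $\lambda_\tau\neq0$ induce distinct embeddings of $k_F$. If some $H^0(\lambda_{\tau_0})_C$ is reducible, then $M(V)$ is not flat.
\end{lemma}

\begin{proof}
Write $\lambda:=\lambda_{\tau_0}$, and choose a submodule $X\subset H^0(\lambda)_C$ of length two, with $X/L(\lambda)\cong L(\nu)$ and $\nu<\lambda$. Let $V'\supset V$ be obtained by replacing the factor $L(\lambda)$ by $X$. We proceed in three steps.

\begin{enumerate}[(a)]
\item The $\textnormal{Lie}(\bU)$-invariants of each factor of $V'$ form its highest weight line. To see this, we may replace $\bG$ by the simply connected cover of its derived group. A restricted simple module remains simple over the Frobenius kernel $\bG_1$ (\cite[II.3.15]{jantzen}). An invariant vector of lower weight generates a $\bG_1$-submodule which misses the highest weight. This settles the simple factors.

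If $X$ had such a vector, then its $\bG_1$-socle would be a $\bG$-submodule strictly containing $L(\lambda)$, hence equal to $X$. The isotypic components of this socle are $\bG$-stable and $X$ is indecomposable, so $X$ would be $L(\lambda)$-isotypic. Steinberg's tensor product theorem would give $\nu=\lambda+p\nu_1$ with $\nu_1$ dominant. This contradicts $\nu<\lambda$.

\item We have $(V')^{U_0}=V^{U_0}$. Indeed, let $v\in(V')^{U_0}$ be nonzero, and let $v_m$ be its component of largest depth $m$. For $\beta\in\Phi^+$ and $x\in\fo$, the component of $(u_\beta(x)-1)v$ of depth $m-\hgt(\beta)$ is $\sum_\tau\overline{\tau(x)}X_{\beta,\tau}v_m$. Here $X_{\beta,\tau}$ is the root vector acting on the factor indexed by $\tau$. By the linear independence of field embeddings, every $X_{\beta,\tau}$ kills $v_m$. Part (a) gives $m=0$.

\item By (b), the nonzero space $(V'/V)^{U_0}$ embeds in $\nH^1(U_0,V)$. This embedding commutes with the $e_g$, where we give $V'/V$ the maps $f_g$ induced from $V'$.

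Since $\lambda$ is restricted, $L(\lambda)$ and $H^0(\lambda)_C$ have the same weight spaces along each string $\lambda-\bbN\alpha$, $\alpha\in\Pi$. So $\lambda-\nu$ involves at least two simple roots. For each of these roots $\alpha$, the map $p_{\omega_\alpha}$ vanishes on $V'/V$. Hence $\nH^1(U_0,V)$ has a constituent with $|S(\fc)|\geq2$. By Corollary \ref{numerical} we get $\delta(V)\geq1$, and Theorem \ref{main} applies.\qedhere
\end{enumerate}
\end{proof}

\begin{thm}\label{alcove}
Suppose $F/\qp$ is unramified, and let $V=\bigotimes_\tau L(\lambda_\tau)$ with every $\lambda_\tau$ $p$-restricted and $p$-regular. Then $M(V)$ is flat over $\cH$ if and only if every $\lambda_\tau$ lies in the lowest alcove.
\end{thm}

\begin{proof}
The condition is sufficient by Theorem \ref{free}. Suppose $\lambda_\tau$ lies in another alcove. Reflection in a suitable wall of that alcove gives a dominant weight $\nu<\lambda_\tau$, and $L(\nu)$ is a composition factor of $H^0(\lambda_\tau)_C$ by \cite[II.7.18]{jantzen}. Now apply Lemma \ref{weyl}.
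\end{proof}

\bigskip

\section{The trivial weight}\label{trivial}

Let $\Delta_n$ be the group of upper unitriangular integer matrices of size $n$. Dwyer \cite{dwyer} computed its homology at the primes $p\geq n-1$. At smaller primes, the Lie algebra is known to have additional cohomology \cite{UGA}. We need such a class for the group, in a degree below the rank.

\begin{lemma}\label{torsion}
The group $\nH^{p+1}(\Delta_{p+2},\bbZ)$ has an element of order $p$.
\end{lemma}

\begin{proof}
Using blocks of sizes $2$ and $p$, write $\Delta_{p+2}=\Delta'\rtimes\langle u\rangle$. Here $\Delta'=A\rtimes\Delta_p$, the group $A=\bbZ^p\oplus\bbZ^p$ consists of pairs of rows $(x,y)$, and $u$ centralizes $\Delta_p$ and acts on $A$ by $(x,y)\longmapsto(x+y,y)$. By the Wang sequence, the cokernel of $u^*-1$ on $\nH^p(\Delta',\bbZ)$ embeds in $\nH^{p+1}(\Delta_{p+2},\bbZ)$. We construct an element of this cokernel whose order is finite and divisible by $p$.

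The nilmanifold of $\bbZ^p\rtimes\Delta_p$ is an oriented torus bundle, with a section, over the nilmanifold of $\Delta_p$. The Poincar\'e dual of the section is a class $\kappa\in\nH^p(\bbZ^p\rtimes\Delta_p,\bbZ)$ which restricts to a generator of $\nH^p(\bbZ^p,\bbZ)$. After subtracting an inflated class, we may assume that $\kappa$ restricts to $0$ on $\Delta_p$. For $(a,b)\in\bbZ^2$, let $\kappa_{a,b}\in\nH^p(\Delta',\bbZ)$ be the pullback of $\kappa$ under the homomorphism $(x,y;\gamma)\longmapsto(ax+by;\gamma)$. Then $u^*\kappa_{a,b}=\kappa_{a,a+b}$. We claim that $\kappa_{0,1}$ has the required properties.

\begin{enumerate}[(a)]
\item By Nomizu's theorem \cite{nomizu}, the rational cohomology of these groups is naturally that of their Lie algebras. So the image of $\kappa_{a,b}$ in $\nH^p(\Delta',\bbQ)$ is a polynomial function of $(a,b)$, and it vanishes at $(0,0)$. Write it as a sum of homogeneous parts $\kappa^{(m)}_{a,b}$ with $m\geq1$. Taking finite differences in $b$ gives
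$$(u^*-1)^m\kappa^{(m)}_{1,0}=m!\,\kappa^{(m)}_{0,1}.$$
Hence $\kappa_{0,1}$ has finite order in the cokernel.

\item Suppose that $c\,\kappa_{0,1}=(u^*-1)\xi$ with $c\in\bbZ$ and $\xi\in\nH^p(\Delta',\bbZ)$. We restrict this equation to $A$. The ring $\nH^*(A,\bbZ)$ is the exterior algebra on the coordinates $x_j,y_j$ for $1\leq j\leq p$, with $u^*x_j=x_j+y_j$ and $u^*y_j=y_j$. For $R\subset\{1,\ldots,p\}$, let $\zeta_R$ be the ordered wedge product whose $j$-th factor is $x_j$ if $j\in R$, and $y_j$ otherwise. Put $\zeta_i:=\sum_{|R|=i}\zeta_R$. Then $\kappa_{0,1}$ restricts to $\pm\zeta_0$.

The restriction of $\xi$ is $\Delta_p$-invariant, so it is killed by the Lie algebra of $\Delta_p$. The same is then true of its component $\xi'$ of degree one in each index $j$. Thus $\xi'$ is a highest weight vector for $\GL_p(\bbQ)$ of weight $\det^{\pm1}$, or zero, and permutation matrices act on it by the sign. It follows that $\xi'=\sum_ic_i\zeta_i$ with $c_i\in\bbZ$, and we have $(u^*-1)\xi'=\pm c\,\zeta_0$. For $i\geq1$,
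$$(u^*-1)\zeta_i\in(p-i+1)\zeta_{i-1}+\sum_{i'<i-1}\bbZ\zeta_{i'}.$$
Considering the largest $i$ with $c_i\neq0$ shows that $c_i=0$ for $i\geq2$. Therefore $c=\pm pc_1$.\qedhere
\end{enumerate}
\end{proof}

\begin{thm}\label{threshold}
Let $G=\GL_n(\qp)$ and $K=\GL_n(\bbZ_p)$. Then $\cind_K^G(C)$ is flat over $\cH$ if and only if $n\leq p+1$. Its projective dimension is at least $\lfloor n/(p+2)\rfloor$.
\end{thm}

\begin{proof}
The zero weight is $p$-small exactly when $n\leq p+1$. In that case the module is free by Theorem \ref{free}.

Now let $S\subset\Pi$ be of type $A_{p+1}$. The group $U_S$ is the pro-$p$ completion of the finitely generated nilpotent group $\Delta_{p+2}$, so the two have the same mod-$p$ cohomology. By the theorems of Nomizu and Kostant, the Betti number of $\Delta_{p+2}$ in degree $p$ is $|\{w\in W_S:\ell(w)=p\}|$. By Lemma \ref{torsion} and the universal coefficient theorem, the coefficient of $z^p$ in $b_S$ is strictly larger than this number.

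For $J\subsetneq S$, the zero weight is $p$-small for $\bL_J$, so $b_J$ is given by \eqref{kostantcount}. If $b_S$ were also given by that formula, then $a_S$ would be divisible by $z^{p+1}$. Hence the coefficient of $z^p$ in $a_S$ is positive, and $|S|-\ord(a_S)\geq1$.

Finally, put $m:=\lfloor n/(p+2)\rfloor$, and choose mutually orthogonal subsets $S_1,\ldots,S_m\subset\Pi$ of type $A_{p+1}$. By the K\"unneth formula, their union $S$ satisfies $a_S=\prod_ia_{S_i}$. So $\delta(C)\geq m$ by Corollary \ref{numerical}, and the result follows from Theorem \ref{main}.
\end{proof}

\end{document}
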